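\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Singularities of linear systems on $F$-pure pairs]{Singularities of linear systems on $F$-pure pairs in positive characteristic}
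\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Birkar's theorem on singularities of linear systems for $F$-pure pairs, in every dimension and every characteristic $p>0$. On the $F$-pure locus of an $\epsilon$-log canonical pair of dimension $n$ and bounded degree, the log canonical threshold of a divisor of bounded degree is at least $c\epsilon^n$. The exponent $n$ is optimal. The main step constructs logarithmic coordinates of bounded height for valuations of small log discrepancy, using the Bloch--Kato--Gabber theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many boundedness theorems in birational geometry rest on a uniform lower bound for log canonical thresholds. In positive characteristic the expected statement is the following.

\medskip
\noindent\textbf{Threshold problem.} Let $(X,B)$ be a projective $\epsilon$-log canonical pair and let $M\geq0$ be a $\Qq$-Cartier $\Qq$-divisor. Suppose that the dimension of $X$ and the degrees of $X$, $B$ and $M$ are bounded. Show that $(X,B+tM)$ is Kawamata log terminal for some $t>0$ depending only on $\epsilon$, these bounds and the characteristic.

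\medskip
The coefficients of $B$ may be arbitrarily small. Hence the support of $B$ is not bounded, and the problem is nontrivial already for $X=\Pp^n$. We solve it along the $F$-pure locus, with the optimal dependence on $\epsilon$. Throughout, $F$-pure means sharply $F$-pure (Definition \ref{def:fpure}).

\begin{thm}[Corollary \ref{cor:main}]\label{thm:intro-main}
Fix a prime $p$ and positive integers $n,r$. There is a constant $c=c(p,n,r)>0$ with the following property. Let $(X,B)$ be a projective $\epsilon$-log canonical pair of dimension $n$ over an algebraically closed field of characteristic $p$, where $0<\epsilon\leq1$. Let $A$ be a very ample divisor such that $A^n\leq r$ and both $rA\pm(K_X+B)$ are nef. Let $M\geq0$ be a $\Qq$-Cartier $\Qq$-divisor with $M\cdot A^{n-1}\leq r$. Then
\[
a_E(X,B)>c\,\epsilon^n\ord_E(M)
\]
for every divisor $E$ over $X$ such that $(X,B)$ is $F$-pure at the generic point of the center of $E$. In particular, if $(X,B)$ is $F$-pure, then $(X,B+tM)$ is Kawamata log terminal for $0\leq t\leq c\epsilon^n$.
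\end{thm}

When $X$ is smooth, the nefness hypothesis can be replaced by $B\cdot A^{n-1}\leq r$, and it is enough that a slightly smaller boundary be $F$-pure (Corollary \ref{cor:smooth}). We also obtain a uniform lower bound for local volumes (Corollary \ref{cor:volume}). Example \ref{ex:sharp} shows that the exponent $n$ cannot be lowered, even on $\Pp^n$.

Our motivation comes from the abundance conjecture. Qin \cite{Qin26} proved abundance for semi log canonical threefolds in characteristic $p>42$, building on Bernasconi, Witaszek and Xu \cite{BWX26}. In both papers the number $42$ comes from a boundedness theorem, the bound on indices of log Calabi--Yau surfaces. To follow this route in higher dimensions one needs boundedness theorems in characteristic $p$. In characteristic zero the basic such result is the following theorem of Birkar, which is the main step in his proof of the Borisov--Alexeev--Borisov conjecture.

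\begin{thm}[{cf. \cite[Theorem 1.8]{Bir21}}]\label{thm:birkar}
Fix $n,r$ and $\epsilon>0$. There is $t>0$ with the following property. Let $(X,B)$ be a projective $\epsilon$-log canonical pair of dimension $n$ in characteristic zero. Let $A$ be very ample with $A^n\leq r$, and let $M\geq0$ be $\Rr$-Cartier. If $A-B$ and $A-M$ are pseudo-effective, then $(X,B+tM)$ is log canonical.
\end{thm}

Birkar's proof uses resolution of singularities, the minimal model program, vanishing theorems and boundedness of complements. In positive characteristic, boundedness is classical for surfaces \cite{Ale94} and for toric varieties \cite{BB92}, and there are results for threefolds when $p>5$, see for instance \cite{Das19}. In the toric case the mechanism is Diophantine approximation \cite{Hen83,BB92}: a real weight of very small log discrepancy has a multiple close to an integral weight of small log discrepancy.

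To run this argument on an arbitrary variety, one needs coordinates of bounded degree in which a given valuation is almost monomial. We show that a Frobenius splitting supplies them. Below, $\dlog t=\dlog t_1\wedge\dots\wedge\dlog t_n$. The number $\wt_v(\dlog t)\geq0$, defined in Section \ref{subsec:weights}, controls how far $v$ is from being monomial in $t_1,\dots,t_n$. The height of a rational function is the degree of its polar divisor.

\begin{thm}[Theorem \ref{thm:coordinates}]\label{thm:intro-coordinates}
There is $N=N(p,n,r)$ with the following property. Let $(X,\Delta)$ be a projective pair of dimension $n$ in characteristic $p$. Let $A$ be very ample with $A^n\leq r$ and $rA-(K_X+\Delta)$ nef. Let $v$ be a divisorial valuation at whose center $(X,\Delta)$ is $F$-pure. Then there are a cyclic cover $Y\to X$ of degree dividing $p-1$, an extension $v'$ of $v$, and functions $t_1,\dots,t_n\in k(Y)$ of height at most $N$, such that
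\[
\wt_{v'}(\dlog t)\leq 2\,a_v(X,\Delta).
\]
\end{thm}

The threshold problem is not settled here in full. Theorem \ref{thm:intro-main} says nothing about divisors centered in the non-$F$-pure locus, and we do not prove the Borisov--Alexeev--Borisov conjecture or new cases of abundance. The constant $c$ depends on $p$, and we do not compute it. On the other hand, $F$-purity enters only through Theorem \ref{thm:intro-coordinates}.

\medskip
\noindent\textbf{Outline of the proof of Theorem~\ref{thm:intro-main}.}
A local splitting of a high power of Frobenius compatible with $B$ can be chosen with poles of bounded degree. This is the regularity argument of Keeler \cite{Kee08} and Schwede \cite{Sch14}. Restricting it to a single Frobenius gives a splitting that lies in a bounded family. The new splitting forgets $B$, but the log discrepancy of $v$ grows by a factor of at most two. Here we read splittings as boundaries, as in \cite{SS10}, and log discrepancies as valuations of Frobenius traces, as in \cite{Can20}.

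On a tame cover the splitting is given by a top form fixed by the Cartier operator. By the Bloch--Kato--Gabber theorem this form is a sum of forms $\dlog t$, and a compactness argument bounds their heights. One summand has weight at most that of the sum. This proves Theorem \ref{thm:intro-coordinates}.

In Section \ref{sec:approximation} we expand a function of large degree in the basis of monomials in $t$ over a high Frobenius power of the function field. The coefficients have bounded height and compute $v$ with a small error. This is a variant of uniform approximation by multiplier ideals \cite{ELS03}. It remains to approximate $v$ on functions of bounded height. In an ultraproduct, and modulo the error, $v$ becomes an Abhyankar valuation, so the theorem of Knaf and Kuhlmann provides a toric chart. Dirichlet's theorem in that chart gives an integer-valued valuation of small log discrepancy, to which $\epsilon$-log canonicity applies. Neither global resolution of singularities nor the minimal model program is used.

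\medskip
\noindent\textbf{AI disclosure.}
This paper was written by Claude, an AI system.

\section{Preliminaries}

We fix a prime $p$ and a dimension $n\geq1$. The ground field $k$ is algebraically closed of characteristic $p$, and no constant depends on $k$.

\begin{itemize}
\item Varieties are irreducible.
\item The letter $q$ denotes a power $p^e$.
\item For $t=(t_1,\dots,t_n)$ and $I\in\Zz^n$ we write $t^I=\prod t_j^{I_j}$. The condition $0\leq I<q$ is meant coordinatewise, and $\mathbf1=(1,\dots,1)$.
\item For a function field $K/k$ of dimension $n$ we put $\omega_K=\Omega^n_{K/k}$. The Cartier operator $\Car\colon\omega_K\to\omega_K$ is additive and satisfies $\Car(f^p\eta)=f\,\Car(\eta)$. If $\dlog t\neq0$, then the $t^I$ with $0\leq I<q$ form a basis of $K$ over $K^q$. Moreover $\Car^e(t^I\dlog t)$ equals $t^{I/q}\dlog t$ if $I\in q\Zz^n$, and is zero otherwise.
\end{itemize}

\subsection{Pairs and singularities}

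\begin{definition}
A \emph{pair} $(X,B)$ is a normal variety $X$ with a $\Qq$-divisor $B\geq0$ such that $K_X+B$ is $\Qq$-Cartier. A \emph{divisor over $X$} is a prime divisor $E$ on a normal variety with a birational morphism to $X$. Its log discrepancy is denoted by $a_E(X,B)$. The pair is \emph{$\epsilon$-log canonical} (resp. \emph{Kawamata log terminal}) if $a_E(X,B)\geq\epsilon$ (resp. $>0$) for every such $E$.

A \emph{divisorial valuation} is a valuation $v=\lambda\ord_E$ with $\lambda\in\Rr_{>0}$. We set $a_v(X,B)=\lambda a_E(X,B)$, and regard the center of $v$ as a scheme-theoretic point of $X$.
\end{definition}

\begin{definition}\label{def:fpure}
A pair $(X,\Delta)$ is \emph{$F$-pure} at a point $\xi$ if the map
\[
\Oo_X\to F^e_*\Oo_X(\lceil(q-1)\Delta\rceil)
\]
splits at $\xi$ for some $e>0$. It then splits for every multiple of $e$ (see \cite{Sch08}).
\end{definition}

Put $\mathcal G_e=\Oo_X(\lfloor(1-q)(K_X+\Delta)\rfloor)$, and view its sections as elements of $\omega_K^{\otimes(1-q)}$. By duality, $F^e_*\mathcal G_e$ is the sheaf of maps $F^e_*\Oo_X(\lceil(q-1)\Delta\rceil)\to\Oo_X$. A section $\sigma$ corresponds to the map
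\begin{equation}\label{eq:trace}
\Phi_\sigma(f)=\Car^e(f\sigma\omega^{\otimes q})/\omega,
\end{equation}
where $\omega\in\omega_K$ is any nonzero form. Thus $(X,\Delta)$ is $F$-pure at $\xi$ exactly when the map $F^e_*\mathcal G_e\to\Oo_X$, $\sigma\mapsto\Phi_\sigma(1)$, is surjective at $\xi$ for some $e>0$.

\subsection{Weights of pluricanonical forms}\label{subsec:weights}

Let $v=\lambda\ord_E$ be a divisorial valuation of $K$, and let $\eta\in\omega_K^{\otimes m}$ with $m\in\Zz$. The \emph{weight} of $\eta$ is
\[
\wt_v(\eta)=\lambda(\ord_E\eta+m),
\]
with $\wt_v(0)=+\infty$; compare \cite{MN15,Tem16}. Weights add under tensor products, and the weight of a sum is at least the minimum of the weights of its terms.

\begin{lem}\label{lem:weights}
Let $v$ be a divisorial valuation of $K$.
\begin{enumerate}
\item We have $\wt_v(\dlog t)\geq0$ for all $t\in(K^*)^n$, with equality for some $t$.
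\item We have $\wt_v(\Car^e\eta)\geq\wt_v(\eta)/q$ for all $\eta\in\omega_K$.
\item Let $(X,B)$ be a projective pair with function field $K$, and let $m(K_X+B)$ be Cartier. If $\eta$ is a section of $\Oo_X(m(K_X+B))$ near the center of $v$, then $\wt_v(\eta)\geq m\,a_v(X,B)$. Equality holds if $\eta$ is a local generator.
\item Let $K'/K$ be Galois of degree prime to $p$, and let $v'$ extend $v$. Then $\wt_{v'}(\eta)=\wt_v(\eta)$ for all $\eta\in\omega_K^{\otimes m}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_1$ be a uniformizer along $E$. Let $z_2,\dots,z_n$ be units whose residues form a separating transcendence basis of $k(E)$. Then $\wt_v(\dlog z)=0$. Each $\dlog t_j$ is the sum of an integer multiple of $\dlog z_1$ and a form regular along $E$. This gives (1).

For (2) we may assume $e=1$. Write $\eta=f\dlog z$ and $f=\sum_{0\leq I<p}z^If_I^p$. The residues of $z_2,\dots,z_n$ form a $p$-basis of $k(E)$, so $v(f)=\min_Iv(z^If_I^p)$. Since $\Car\eta=f_0\dlog z$, the claim follows.

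Assertion (3) is the definition of the log discrepancy. In (4) the extension is tamely ramified with separable residue field extension, so $\dlog z$ still has a simple pole along the divisor of $v'$.
\end{proof}

\subsection{Logarithmic forms and Abhyankar valuations}

We use the following two theorems.

\begin{thm}[{Bloch--Kato--Gabber, cf. \cite[Theorem 2.1]{BK86}}]\label{thm:bkg}
Let $K$ be a function field of dimension $n$ over a perfect field of characteristic $p$. Every $\eta\in\omega_K$ with $\Car\eta=\eta$ is a finite sum of forms $\dlog t$ with $t\in(K^*)^n$.
\end{thm}

A valuation of $K/k$, of arbitrary rank, is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field over $k$ add up to $n$. This property is preserved by finite extensions of $K$.

\begin{thm}[{cf. \cite[Theorem 1.1]{KK05}}]\label{thm:kk}
Let $\bar v$ be an Abhyankar valuation of $K/k$ of rational rank $\rho$. Every finite subset of its valuation ring lies in a smooth $k$-subalgebra $S$ of the valuation ring with the following properties. The fraction field of $S$ is $K$. The center of $\bar v$ on $S$ has height $\rho$, and is generated by elements $z_1,\dots,z_\rho$ whose values are linearly independent over $\Qq$.
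\end{thm}

\subsection{Heights and ultraproducts}

Let $\pi\colon Y\to\Pp^n_k$ be a finite separable surjection from a normal variety. Let $x_1,\dots,x_n$ be the affine coordinates, and let $H$ be the pullback of the hyperplane at infinity. We put
\[
U=Y\setminus H,\qquad R_j=H^0(Y,jH),\qquad \omega=dx_1\wedge\dots\wedge dx_n.
\]
The degree of a Weil divisor $D$ is $\deg D=D\cdot H^{n-1}$. The \emph{height} $h(f)$ of $f\in k(Y)^*$ is the degree of its polar divisor, and $h(0)=0$. We have $h(1/f)=h(f)$, and both $h(f+g)$ and $h(fg)$ are at most $h(f)+h(g)$.

\begin{definition}
The cover $\pi$ is \emph{$N$-bounded} if $\deg\pi\leq N$, $\deg K_Y\leq N$, and $k(Y)$ is generated over $k$ by at most $N$ elements of height at most $N$.
\end{definition}

\begin{lem}\label{lem:denominator}
For every effective Weil divisor $D$ on $Y$ there is a nonzero polynomial $b\in k[x]$ of degree at most $\deg D$ with $\divi(b)|_U\geq D|_U$. Every $f\in k(Y)^*$ can be written as $g/b$, where $g\in R_{2h(f)}$ and $b$ is a polynomial of degree at most $h(f)$.
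\end{lem}

\begin{proof}
Take for $b$ an equation of $\pi_*D$ on $\mathbb A^n$. For the second assertion apply this to the polar divisor of $f$, all of whose coefficients are at most $h(f)$.
\end{proof}

Fix a nonprincipal ultrafilter on $\mathbb N$. ``Almost all $i$'' refers to this ultrafilter. We write $\alpha_i=O(\beta_i)$ if there is a constant $C$ with $|\alpha_i|\leq C\beta_i$ for almost all $i$.

Let $Y_i\to\Pp^n_{k_i}$ be a sequence of $N$-bounded covers with function fields $K_i$. The ultraproduct $\bk$ of the $k_i$ is an algebraically closed field of characteristic $p$. In the ultraproduct of the $K_i$, the classes of sequences $(f_i)$ with $h(f_i)=O(1)$ form a subfield $\bK$. For $f\in\bK$ we write $(f_i)$ for a representing sequence.

\begin{lem}\label{lem:limit-field}
The field $\bK$ is a finite separable extension of $\bk(x)$. A polynomial identity between elements of $\bK$ and their derivatives $\partial/\partial x_j$ holds in $\bK$ if and only if it holds in $K_i$ for almost all $i$.
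\end{lem}

\begin{proof}
Let $g\in H^0(Y_i,jH)$. Its minimal polynomial over $k_i(x)$ is separable of degree at most $N$, and the coefficients are polynomials of degree at most $Nj$. By Lemma \ref{lem:denominator}, every element of $\bK$ is therefore separable of degree at most $N$ over $\bk(x)$. The first assertion follows from the primitive element theorem.

The derivations $\partial/\partial x_j$ of the $K_i$ induce derivations of their ultraproduct. On $\bK$ these agree with the usual ones, because a derivation extends uniquely to a separable algebraic extension. This gives the second assertion.
\end{proof}

We also need the following facts from \cite{vdDS84}. Let $J\subset\bk[T_1,\dots,T_l]$ be an ideal, and let $J_i\subset k_i[T_1,\dots,T_l]$ be generated by representatives of a finite set of generators of $J$. A polynomial $G$ lies in $J$ if and only if $G_i\in J_i$ for almost all $i$. The ideal $J$ is prime if and only if $J_i$ is prime for almost all $i$.

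\section{Logarithmic coordinates of bounded height}

The goal of this section is Theorem \ref{thm:coordinates}. We begin with a uniform version of Theorem \ref{thm:bkg}.

\begin{lem}\label{lem:uniform-bkg}
For every $N$ there is $N'=N'(p,n,N)$ with the following property. Let $Y\to\Pp^n$ be an $N$-bounded cover, and let $g\in k(Y)$ satisfy $h(g)\leq N$ and $\Car(g\omega)=g\omega$. Then $g\omega$ is a sum of forms $\dlog t$ with $h(t_j)\leq N'$ for all $j$.
\end{lem}

\begin{proof}
Otherwise choose a counterexample $(Y_i,g_i)$ for $N'=i$, and let $g\in\bK$ be the class of $(g_i)$. By Lemma \ref{lem:limit-field} we can write $g=\sum_{0\leq I<p}x^Ig_I^p$ in $\bK$. The same expansion holds in $K_i$ for almost all $i$. In each of these fields the condition $\Car(g\omega)=g\omega$ says that $g_{(p-1)\mathbf1}=g$. Hence it holds in $\bK$.

By Theorem \ref{thm:bkg}, $g\omega$ is a finite sum of forms $\dlog t$ with entries in $\bK^*$. By Lemma \ref{lem:limit-field} this identity holds in $K_i$ for almost all $i$. Its entries have height $O(1)$, which contradicts the choice of the $g_i$.
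\end{proof}

\begin{thm}\label{thm:coordinates}
For every $r$ there is $N=N(p,n,r)$ with the following property. Let $(X,\Delta)$ be a projective pair of dimension $n$. Let $A$ be very ample with $A^n\leq r$ and $rA-(K_X+\Delta)$ nef. Let $v$ be a divisorial valuation at whose center $(X,\Delta)$ is $F$-pure. Then there are finite morphisms
\[
Y\xrightarrow{\ \mu\ }X\xrightarrow{\ \pi\ }\Pp^n,
\]
an extension $v'$ of $v$ to $k(Y)$, and $t\in(k(Y)^*)^n$, such that:
\begin{enumerate}
\item $\pi^*\Oo(1)\simeq\Oo_X(A)$, and $\mu$ is cyclic of degree dividing $p-1$;
\item $\pi\circ\mu$ is an $N$-bounded cover, and $v'$ is centered over $\mathbb A^n$;
\item $h(t_j)\leq N$ for all $j$, and $\wt_{v'}(\dlog t)\leq2a_v(X,\Delta)$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $K=k(X)$, $L=K_X+\Delta$ and $a=a_v(X,\Delta)$. Let $\xi$ be the center of $v$.

Let $\pi\colon X\to\Pp^n$ be a general linear projection. It is finite and separable of degree $A^n\leq r$, and we may assume $\xi\notin H$. A general curve section of $X$ is smooth of degree at most $r$, so $\deg K_X\leq r^2$. Ratios of sections of $A$ have height at most $r$, and $n+r$ of them generate $K$. Thus $\pi$ is $(n+r^2)$-bounded.

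\medskip
\textit{Step 1.} We find a splitting with poles of bounded order. Put $l=r+n+1$, and let $\mathcal G_e$ be as in Section 2.1. Choose $m>0$ such that $mL$ is Cartier, and write $q-1=m\alpha+\beta$ with $0\leq\beta<m$. For $1\leq j\leq n$ we have
\[
\mathcal G_e\bigl(q(l-j)H\bigr)\simeq\Oo_X\bigl(\lfloor-\beta L\rfloor+(\beta+1)(l-j)H\bigr)\otimes\Oo_X\bigl(\alpha m((l-j)H-L)\bigr).
\]
The divisor $(l-j)H-L$ is ample, and the first factor runs through finitely many sheaves. By Serre vanishing, $(F^e_*\mathcal G_e)(lH)$ is $0$-regular with respect to $H$ for $e\gg0$, and so it is globally generated.

Fix such an $e$ for which $F^e_*\mathcal G_e\to\Oo_X$ is surjective at $\xi$. We obtain a section $\sigma\in H^0(X,\mathcal G_e(qlH))$ such that $P=\Phi_\sigma(1)$ is a unit at $\xi$. The map $\Phi=\Phi_\sigma$ satisfies
\begin{equation}\label{eq:degree}
\Phi(R_{qj})\subset R_{j+l}\qquad(j\geq0).
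\end{equation}
Near $\xi$, the form $\sigma^{\otimes m}$ is a section of $\Oo_X(m(1-q)L)$. Hence $\wt_v(\sigma)\geq(1-q)a$ by Lemma \ref{lem:weights}(3). Now \eqref{eq:trace} and Lemma \ref{lem:weights}(2) give $v(\Phi(f))\geq v(f)/q-(1-1/q)a$ for all $f\in K$. Taking $f=1$ shows that $a\geq0$, and therefore
\begin{equation}\label{eq:loss}
v(\Phi(f))\geq\frac{v(f)}q-a\qquad(f\in K).
\end{equation}

\medskip
\textit{Step 2.} We remove the unbounded exponent $e$. Define
\[
\Psi(f)=\frac{\Phi(f^{q/p})}P,\qquad s=\sum_{0\leq I<p}x^{(p-1)\mathbf1-I}\,\Psi(x^I)^p .
\]
The map $\Psi$ is additive, with $\Psi(g^pf)=g\Psi(f)$ and $\Psi(1)=1$. Checking on the basis $x^I$ gives
\[
\Psi(f)=\Car(fs\omega)/\omega\qquad(f\in K).
\]
In particular $\Car(s\omega)=\omega$, so $s\neq0$. By \eqref{eq:degree}, the functions $P$ and $\Phi(x^{Iq/p})$ lie in $R_{n+l}$. Hence $h(s)$ is bounded in terms of $p,n,r$.

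Since $v(P)=0$, inequality \eqref{eq:loss} gives $v(\Psi(f))\geq v(f)/p-a$. Choose $z$ with $\wt_v(\dlog z)=0$, and define $f$ by $fs\omega=\dlog z$. Then $v(f)=-v(s)-\wt_v(\omega)$ and $v(\Psi(f))=-\wt_v(\omega)$. It follows that
\begin{equation}\label{eq:complement}
(p-1)\wt_v(\omega)-v(s)\leq pa.
\end{equation}

\medskip
\textit{Step 3.} We pass to a form fixed by the Cartier operator. Choose $g$ algebraic over $K$ with $g^{p-1}s=1$. Let $\mu\colon Y\to X$ be the normalization of $X$ in $K(g)$. This is a cyclic cover of degree dividing $p-1$. In codimension one it is tame and branched only along the support of $\divi(s)$. Hence $\pi\circ\mu$ is $N_0$-bounded and $h(g)\leq N_0$ for some $N_0=N_0(p,n,r)$. On $Y$ we have
\[
\Car(g\omega)=\Car(g^ps\omega)=g\,\Car(s\omega)=g\omega .
\]
Let $v'$ be any extension of $v$. By Lemma \ref{lem:weights}(4) and \eqref{eq:complement},
\[
\wt_{v'}(g\omega)=\wt_v(\omega)-\frac{v(s)}{p-1}\leq\frac{p}{p-1}\,a\leq2a .
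\]
By Lemma \ref{lem:uniform-bkg}, $g\omega$ is a sum of forms $\dlog t$ whose entries have bounded height. At least one summand has weight at most $\wt_{v'}(g\omega)$, and it has the required properties.
\end{proof}

\section{Approximation by integer-valued valuations}\label{sec:approximation}

No pair appears in this section. Its main result, Theorem \ref{thm:approximation}, extends Dirichlet's approximation theorem from monomial valuations to valuations with logarithmic coordinates of bounded height.

The first lemma reduces the comparison of two valuations to functions of bounded height.

\begin{lem}\label{lem:comparison}
Let $Y\to\Pp^n$ be an $N$-bounded cover. Let $t_1,\dots,t_n$ have height at most $N$, with $\dlog t\neq0$. Let $v$ be a divisorial valuation of $k(Y)$, and let $u$ be a divisorial valuation or the trivial valuation. For every $q=p^e$ and every nonzero $f\in R_q$ there is $f'\in k(Y)^*$ with $h(f')\leq(4n+3)N$ such that
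\[
\frac{v(f)-u(f)}q\leq\wt_v(\dlog t)+\sum_{j=1}^n|v(t_j)-u(t_j)|+v(f')-u(f').
\]
\end{lem}

\begin{proof}
Write $f=\sum_{0\leq I<q}t^If_I^q$. Then
\begin{equation}\label{eq:coefficient}
f_I\dlog t=\Car^e(t^{-I}f\dlog t).
\end{equation}
By Lemma \ref{lem:weights}(1) and (2), for every $I$ we have
\[
v(f)\leq v(t^I)+q\,v(f_I)+q\wt_v(\dlog t).
\]
For some $I$ with $f_I\neq0$ we also have $u(f)\geq u(t^I)+q\,u(f_I)$. Subtracting gives the required inequality with $f'=f_I$.

To bound the height, let $D$ be the sum of $H$ and of the zero and polar divisors of all the $t_j$. Then $\deg D\leq(2n+1)N$. The Cartier operator preserves regular forms, so the form \eqref{eq:coefficient} has no poles outside $D$. Along a component $G$ of $D$ its weight is at least $-\mult_GD$, again by Lemma \ref{lem:weights}. Its order along $G$ is thus at least $-2\mult_GD$. Therefore
\[
\divi(f_I)\geq-\bigl(2D+\divi(\dlog t)\bigr).
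\]
The divisor $2D+\divi(\dlog t)$ is effective, and its degree is $2\deg D+\deg K_Y\leq(4n+3)N$.
\end{proof}

For a divisorial valuation $v$ centered on $U$ we put
\[
\|v\|=\sup\{\,v(f)/h(f)\mid f\in k(Y)\setminus k\,\}.
\]
This number is positive. It is finite by Lemma \ref{lem:denominator}, because the order of a member of $|jH|$ along a fixed divisor over $Y$ is at most a constant times $j$.

\begin{thm}\label{thm:approximation}
For every $N$ there is $C=C(p,n,N)>1$ with the following property. Let $Y\to\Pp^n$ be an $N$-bounded cover, and let $0<\theta\leq1/C$. Let $v$ be a divisorial valuation centered on $U$ with $\|v\|=1$. Suppose that
\[
\wt_v(\dlog t)\leq\theta^n
\]
for some $t_1,\dots,t_n$ of height at most $N$. Then there are an integer-valued divisorial valuation $u$ centered on $U$ and a real number $m>0$ such that:
\begin{enumerate}
\item $m\leq C\theta^{1-n}$;
\item $\wt_u(\dlog t)\leq C\theta$;
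\item $|u(f)-m\,v(f)|\leq C\theta\,h(f)$ for all $f\in k(Y)^*$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose not. For each $i\geq2$ choose a counterexample $(Y_i,\theta_i,v_i,t)$ for $C=i$. Then $\theta_i\to0$. Let $\bk$ and $\bK$ be as in Lemma \ref{lem:limit-field}. The coordinates $t_j$ define elements of $\bK$. For $f\in\bK^*$ we abbreviate $v_i(f_i)$ to $v_i(f)$. All constructions below are made for almost all $i$.

\medskip
\textit{Step 1. The limit valuation is Abhyankar.}
In the ultrapower of the ordered group $\Rr$, the sequences that are $O(\theta_i^n)$ form a convex subgroup. Let $\Gamma$ be the ordered quotient group. The rule $f\mapsto(v_i(f))_i$ defines a valuation $\bar v\colon\bK^*\to\Gamma$ that is trivial on $\bk$.

Let $f=\sum c_It^I$ be a nonzero polynomial with coefficients in $\bk$. Fix $q$ larger than its degree. In $K_i$ the coefficients $f_I$ of \eqref{eq:coefficient} are the constants $c_{I,i}^{1/q}$. By Lemma \ref{lem:weights},
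\[
v_i(f)\leq v_i(t^I)+q\,\theta_i^n\qquad\text{whenever }c_I\neq0 .
\]
Hence $\bar v(f)=\min\{\bar v(t^I)\mid c_I\neq0\}$. So the $t_j$ are algebraically independent over $\bk$, and the restriction of $\bar v$ to $\bk(t)$ is monomial. Since $\bK$ is finite over $\bk(t)$, the valuation $\bar v$ is Abhyankar.

\medskip
\textit{Step 2. A toric chart.}
Apply Theorem \ref{thm:kk} to $\bar v$ and the set $\{x_1,\dots,x_n\}$. We get a smooth algebra $S\subset\bK$ on which $\bar v$ has center $\mathfrak p=(z_1,\dots,z_\rho)$. After inverting an element outside $\mathfrak p$, we can choose units $z_{\rho+1},\dots,z_n\in S$ such that $S$ is \'etale over $\bk[z]=\bk[z_1,\dots,z_n]$. Write
\[
S=\bk[z,T_1,\dots,T_l]/(G_1,\dots,G_l)
\]
with invertible Jacobian determinant. Choosing representatives of the $G_j$ gives \'etale $k_i[z]$-algebras $S_i$. By \cite{vdDS84}, $S_i$ is a domain and $\mathfrak p_i=(z_1,\dots,z_\rho)S_i$ is prime. Moreover, an element of $S\setminus\mathfrak p$ has representatives in $S_i\setminus\mathfrak p_i$.

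The inclusion $S\subset\bK$ induces homomorphisms $S_i\to K_i$. They are injective, because $\dlog z\neq0$ in $\omega_{K_i}$ by Lemma \ref{lem:limit-field}. The generators of $K_i$ of height at most $N$ define elements of $\bK$, which are ratios of elements of $S$. Hence $K_i$ is the fraction field of $S_i$.

Let $0\neq f\in S$. Expand $f$ as a power series in $z_1,\dots,z_\rho$ in the completion of $S_{\mathfrak p}$. Let $\Lambda(f)\subset\Zz_{\geq0}^\rho$ be the finite set of exponents that occur and are minimal for the coordinatewise order. By faithful flatness of completion there is an identity
\begin{equation}\label{eq:expansion}
cf=\sum_{\alpha\in\Lambda(f)}c_\alpha z^\alpha,\qquad c\in S\setminus\mathfrak p,\quad c_\alpha\in S .
\end{equation}
By minimality of the exponents, no $c_\alpha$ lies in $\mathfrak p$.

Put $w_i=(v_i(z_1),\dots,v_i(z_\rho))\in\Rr_{>0}^\rho$. Let $|w_i|$ be its largest coordinate, or zero if $\rho=0$. The terms on the right of \eqref{eq:expansion} have distinct values under $\bar v$. Therefore
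\begin{equation}\label{eq:v-monomial}
v_i(f)=\min_{\alpha\in\Lambda(f)}\langle w_i,\alpha\rangle+O(\theta_i^n).
\end{equation}
In particular $v_i(f)=O(|w_i|+\theta_i^n)$ for every $f\in\bK^*$.

\medskip
\textit{Step 3. The weights are bounded below.}
Since $\|v_i\|=1$, there is a nonconstant $f_i\in K_i$ with $v_i(f_i)\geq h(f_i)/2$. Choose a power $q_i$ of $p$ with $2h(f_i)\leq q_i<2p\,h(f_i)$. By Lemma \ref{lem:denominator} we can write $f_i=g_i/b_i$ with $g_i,b_i\in R_{q_i}$. As $v_i$ is centered on $U$, we have $v_i(g_i)\geq v_i(f_i)\geq q_i/4p$.

Apply Lemma \ref{lem:comparison} to $g_i$ with $u$ trivial. The resulting functions $g_i'$ have bounded height, so they define an element of $\bK^*$. By Step 2,
\[
\frac1{4p}\leq\theta_i^n+\sum_j|v_i(t_j)|+v_i(g'_i)=O(|w_i|+\theta_i^n).
\]
Since $\theta_i\to0$, we conclude that $\rho\geq1$ and $1/|w_i|=O(1)$.

\medskip
\textit{Step 4. Dirichlet's theorem.}
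One coordinate of $w_i/|w_i|$ equals $1$, and there are at most $n-1$ others. By Dirichlet's theorem there is a positive integer $m_i'\leq\lceil1/\theta_i\rceil^{n-1}$ such that each coordinate of $m'_iw_i/|w_i|$ is within $\theta_i$ of an integer. Put $m_i=m_i'/|w_i|$. We get a nonzero vector $w_i'\in\Zz_{\geq0}^\rho$ with
\begin{equation}\label{eq:dirichlet}
m_i=O(\theta_i^{1-n}),\qquad \max_j|w_{i,j}'-m_iw_{i,j}|\leq\theta_i .
\end{equation}

Identify the completion of $(S_i)_{\mathfrak p_i}$ with $\kappa_i[[z_1,\dots,z_\rho]]$, using the coefficient field $\kappa_i$ that contains $k_i(z_{\rho+1},\dots,z_n)$. Let $u_i$ be the restriction to $K_i$ of the monomial valuation with weights $w'_i$. It is integer-valued and nonnegative on $S_i$. Since $S_i$ contains the $x_j$, it is centered on $U$.

On $k_i(z)$, the valuation $u_i$ is the toric valuation with weights $(w_i',0)$. It is unramified over that valuation, because $S_i$ is \'etale over $k_i[z]$. Hence $u_i$ is divisorial and $\wt_{u_i}(\dlog z)=0$.

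For $0\neq f\in S$, identity \eqref{eq:expansion} holds in $S_i$ with coefficients outside $\mathfrak p_i$. Thus $u_i(f)=\min_{\alpha\in\Lambda(f)}\langle w_i',\alpha\rangle$. We compare this with \eqref{eq:v-monomial}, using \eqref{eq:dirichlet} and $m_i\theta_i^n=O(\theta_i)$. Taking ratios, we obtain
\begin{equation}\label{eq:bounded-height}
u_i(f)-m_iv_i(f)=O(\theta_i)\qquad\text{for every }f\in\bK^*.
\end{equation}

Let $\varphi=\dlog t/\dlog z\in\bK^*$. By Lemma \ref{lem:weights}(1) we have $v_i(\varphi)\leq\wt_{v_i}(\dlog t)\leq\theta_i^n$. Therefore
\begin{equation}\label{eq:u-weight}
0\leq\wt_{u_i}(\dlog t)=u_i(\varphi)\leq m_i\theta_i^n+O(\theta_i)=O(\theta_i).
\end{equation}

\medskip
\textit{Step 5. Functions of arbitrary height.}
By \eqref{eq:dirichlet} and \eqref{eq:u-weight}, the pair $(u_i,m_i)$ satisfies (1) and (2) with $C=i$ for almost all $i$. So it violates (3). That is, there are nonconstant $f_i\in K_i$ with
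\begin{equation}\label{eq:violation}
|u_i(f_i)-m_iv_i(f_i)|>i\,\theta_i\,h(f_i).
\end{equation}
As in Step 3, write $f_i=g_i/b_i$ with $g_i,b_i\in R_{q_i}$ and $q_i<2p\,h(f_i)$.

Apply Lemma \ref{lem:comparison} to each of $g_i$ and $b_i$, for the valuations $m_iv_i$ and $u_i$ in both orders. This produces four sequences of functions of bounded height. Estimate \eqref{eq:bounded-height} applies to these sequences and to the $t_j$. The weight of $\dlog t$ is $O(\theta_i)$ for both valuations. Hence
\[
u_i(g_i)-m_iv_i(g_i)=O(q_i\theta_i),\qquad u_i(b_i)-m_iv_i(b_i)=O(q_i\theta_i).
\]
This contradicts \eqref{eq:violation}.
\end{proof}

\section{The lower bound for log canonical thresholds}

We now prove the main result in a form where the $\epsilon$-log canonical boundary and the $F$-pure boundary may differ. Degrees on $X$ are taken with respect to $A$.

\begin{thm}\label{thm:two-boundaries}
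For every $r$ there is $c_0=c_0(p,n,r)>0$ with the following property. Let $(X,B)$ and $(X,\Delta)$ be projective pairs of dimension $n$, let $A$ be very ample with $A^n\leq r$, and let $0<\epsilon\leq1$. Let $E$ be a divisor over $X$. Assume that:
\begin{enumerate}
\item $(X,B)$ is $\epsilon$-log canonical, $\deg B\leq r$, and $rA+K_X+B$ is nef;
\item $(X,\Delta)$ is $F$-pure at the center of $\ord_E$, and $rA-(K_X+\Delta)$ is nef.
\end{enumerate}
Then every $\Qq$-Cartier $\Qq$-divisor $M\geq0$ with $\deg M\leq r$ satisfies
\[
a_E(X,B)+a_E(X,\Delta)\geq c_0\,\epsilon^n\ord_E(M).
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:coordinates} to $(X,\Delta)$ and $v=\ord_E$. We obtain $N$, $Y$, $v'$ and $t$. Rescale $v$ and $v'$ so that $\|v'\|=1$. We represent $A$ by the pullback of the hyperplane at infinity, which does not contain the center of $v$. Below, $C_1,C_2,C_3$ depend only on $p,n,r$.

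First we bound $v(M)$. Choose $j>0$ such that $jM$ is Cartier. By Lemma \ref{lem:denominator} there is a polynomial $b$ of degree at most $jr$ with $\divi(b)\geq jM$ on $X\setminus A$. Its height on $Y$ is at most $Njr$. Hence
\begin{equation}\label{eq:M}
v(M)\leq v(b)/j\leq Nr .
\end{equation}

Recall that $a_v(X,\Delta)\geq0$. Define $\theta>0$ by
\[
\theta^n=2\bigl(a_v(X,B)+a_v(X,\Delta)\bigr).
\]
Then $\wt_{v'}(\dlog t)\leq\theta^n$ and $a_v(X,B)\leq\theta^n$. In view of \eqref{eq:M}, it suffices to bound $\theta/\epsilon$ from below. Let $C$ be the constant of Theorem \ref{thm:approximation}. If $\theta>1/C$ we are done, since $\epsilon\leq1$. Otherwise that theorem gives an integer-valued divisorial valuation $u'$ of $k(Y)$ and a number $m$. Its restriction $u$ to $k(X)$ is a positive integer multiple of $\ord_{E'}$ for some divisor $E'$ over $X$. Hence
\[
a_u(X,B)\geq\epsilon .
\]

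The divisor $K_X+B+(r+1)A$ is ample. For sufficiently divisible $d$, choose a section $\eta$ of $d(K_X+B+(r+1)A)$ that does not vanish at the center of $v$, and regard it as a rational $d$-canonical form. Both $u$ and $v$ are centered on $X\setminus A$. By Lemma \ref{lem:weights}(3) and (4),
\[
\wt_{v'}(\eta)=d\,a_v(X,B),\qquad\wt_{u'}(\eta)\geq d\,a_u(X,B).
\]

Write $\eta=f\,(\dlog t)^{\otimes d}$ with $f\in k(Y)^*$. The polar divisor of $\eta$ on $Y$ is at most the pullback of $d(B+(r+1)A)$. The zero divisor of $\dlog t$ has degree at most $\deg K_Y+2nN$. So $h(f)\leq C_1d$. Also $v'(f)\leq\wt_{v'}(\eta)\leq d\theta^n$, by Lemma \ref{lem:weights}(1). The three conclusions of Theorem \ref{thm:approximation} now give
\[
\epsilon\leq a_u(X,B)\leq\frac{u'(f)}d+\wt_{u'}(\dlog t)\leq\frac{m\,v'(f)}d+C_2\theta\leq m\theta^n+C_2\theta\leq C_3\theta .
\]
This is the required bound.
\end{proof}

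\begin{cor}\label{cor:main}
Theorem \ref{thm:intro-main} holds.
\end{cor}

\begin{proof}
The divisor $K_X+(n+1)A$ is linearly equivalent to the ramification divisor of a separable finite projection, so $\deg K_X\geq-(n+1)r$. As $rA-(K_X+B)$ is nef, we get $\deg B\leq r':=(r+n+1)r$. Apply Theorem \ref{thm:two-boundaries} with $\Delta=B$, and take $c=c_0(p,n,r')/3$. The inequality is strict because $a_E(X,B)>0$.
\end{proof}

\begin{cor}\label{cor:smooth}
There is $c=c(p,n,r)\in(0,1)$ with the following property. Let $X$ be smooth and projective of dimension $n$, and let $A$ be very ample with $A^n\leq r$. Let $B$ and $M$ be effective $\Qq$-divisors of degree at most $r$, such that $(X,B)$ is $\epsilon$-log canonical with $0<\epsilon\leq1$. Let $0\leq t\leq c\epsilon^n$ be rational. Then $(X,B+tM)$ is Kawamata log terminal at every point where $(X,(1-t)B)$ is $F$-pure.
\end{cor}

\begin{proof}
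Let $D$ be an effective divisor of degree $d$, and let $\xi\in X$ be a closed point. A general linear projection $\pi\colon X\to\Pp^n$ is \'etale at $\xi$, and the other points of the fiber through $\xi$ lie outside $D$. So the effective divisor $D'=\pi^*\pi_*D-D\sim dA-D$ misses $\xi$. Hence $dA-D$ is nef. Since $\deg D'\leq dr$, the same argument shows that $drA-D'$ is nef. Thus both $drA\pm D$ are nef.

Apply this to multiples of $B$ and to a ramification divisor in $|K_X+(n+1)A|$, whose degree is bounded. We see that the degree and nefness hypotheses of Theorem \ref{thm:two-boundaries} hold for $B$, for $\Delta=(1-t)B$ and for the divisor $B+M$, with some $r'=r'(n,r)$ in place of $r$. If $(X,\Delta)$ is $F$-pure at the center of $\ord_E$, we obtain
\[
2a_E(X,B)+t\ord_E(B)\geq c_0\epsilon^n\ord_E(B+M).
\]
For $t\leq c_0\epsilon^n/3$ this gives $2a_E(X,B)\geq3t\ord_E(M)$. Therefore
\[
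a_E(X,B+tM)\geq a_E(X,B)/3>0.\qedhere
\]
\end{proof}

For a divisorial valuation $v$ centered at a closed point $\xi$, let $\operatorname{vol}(v)$ be the limit of $n!\,\lambda^{-n}\dim_k\Oo_{X,\xi}/\{v\geq\lambda\}$ as $\lambda\to\infty$.

\begin{cor}\label{cor:volume}
In the situation of Theorem \ref{thm:intro-main}, let $\xi$ be a closed point at which $(X,B)$ is $F$-pure. Then every divisorial valuation $v$ centered at $\xi$ satisfies
\[
a_v(X,B)^n\operatorname{vol}(v)\geq c^n\epsilon^{n^2}.
\]
\end{cor}

\begin{proof}
Let $\lambda>0$ satisfy $\lambda^n\operatorname{vol}(v)<1\leq A^n$. Counting dimensions gives an effective $M\sim_\Qq A$ with $v(M)\geq\lambda$. By Theorem \ref{thm:intro-main} we have $a_v(X,B)\geq c\epsilon^n\lambda$. Now take the supremum over $\lambda$.
\end{proof}

We finish by showing that the exponent $n$ is optimal. This is clear for $n=1$.

\begin{ex}\label{ex:sharp}
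Let $n\geq2$, and let $|\cdot|_1$ denote the $\ell^1$-norm on $\Rr^n$. Fix a badly approximable vector $\zeta$ with $|\zeta|_1=1$, very close to $\mathbf1/n$. This means that there is $c_1>0$ with
\[
|w-\lambda\zeta|_1\geq c_1|w|_1^{-1/(n-1)}\qquad(0\neq w\in\Zz^n,\ \lambda\in\Rr).
\]
For example, the coordinates of $\zeta$ may be a $\Qq$-basis of a real number field of degree $n$.

Let $\delta>0$ be a small rational number. Choose positive integers $d_1,\dots,d_n$ such that $b=(1/d_1,\dots,1/d_n)$ satisfies $\bigl|\,b/|b|_1-\zeta\,\bigr|_1\leq\delta$. Put $d=\max d_j$. Then $\beta=\sum_j(d/d_j-1)$ is at most $1/2$.

On $\Pp^n$, with coordinates $X_0,\dots,X_n$ and coordinate hyperplanes $H_0,\dots,H_n$, consider the linear system spanned by the monomials $X_j^{d_j}X_0^{d-d_j}$ for $1\leq j\leq n$. For $m$ large and divisible, let $B$ be $1/m$ times the sum of $(1-\delta)m|b|_1$ general members. Specializing $(1-\delta)m/d_j$ of them to the $j$-th monomial turns $B$ into
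\[
(1-\delta)(H_1+\dots+H_n+\beta H_0).
\]
Thus $\deg B\leq n+1$. For $q\gg0$, the product of the $\lceil(q-1)/m\rceil$-th powers of the equations of the members does not lie in $(X_0^q,\dots,X_n^q)$, since this holds after the specialization. By Fedder's criterion, $(\Pp^n,B)$ is $F$-pure.

Consider a nontrivial toric valuation with nonnegative integral weights $(w_0,w)$, where $w=(w_1,\dots,w_n)$ and at least one of the $n+1$ weights is zero. If $w_0\geq1$, the specialization shows that its log discrepancy is at least $(1-\beta)w_0\geq1/2$. If $w_0=0$, put $\nu=\min_jd_jw_j$. The log discrepancy is then
\[
\delta|w|_1+(1-\delta)|w-\nu b|_1\geq\tfrac12\Bigl(\delta|w|_1+c_1|w|_1^{-1/(n-1)}\Bigr)\geq2c_2\delta^{1/n},
\]
where $c_2>0$ does not depend on $\delta$. Put $\epsilon=c_2\delta^{1/n}$.

Let $W$ be a smooth toric model that resolves the linear system. The crepant pullback of $B$ is the sum of a toric divisor with coefficients at most $1-2\epsilon$ and a moving part. No point of $W$ lies on more than $n-1$ of the moving members. So for $m$ large the moving part has multiplicity at most $\epsilon$ at every point. Every divisor $E$ then satisfies
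\[
a_E(\Pp^n,B)\geq2\epsilon\,a_E(W,0)-\epsilon\,a_E(W,0)\geq\epsilon,
\]
and $(\Pp^n,B)$ is $\epsilon$-log canonical.

On the other hand, the toric valuation with weights $(0,b)$ shows that the log canonical threshold of $H_1$ with respect to $(\Pp^n,B)$ is at most $\delta d_1|b|_1\leq2n\delta$. This is a constant multiple of $\epsilon^n$.
\end{ex}

\end{document}
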